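\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{hyp}{Hypothesis}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[lemma]{Remark}
\newcommand{\F}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\CC}{\mathcal C}
\newcommand{\Net}{\mathcal N}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{\bf Smooth periodic solutions of nonlinear wave equations with no excluded frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the equation $u_{tt}+\Lambda u+Vu+f(u)=0$ on a box of any dimension, where $\Lambda$ is a positive Fourier multiplier of polynomial growth, $V$ is a bounded convolution potential and $f$ is an odd polynomial with a cubic leading term at the origin. We prove that, for almost every $V$, each linear mode continues to $C^\infty$ periodic solutions for \emph{all} frequencies in a one-sided neighbourhood of its own. This is Lyapunov's centre theorem without the Cantor set of frequencies that small divisors usually impose. We also prove that, for almost every $V$, the string $u_{tt}-u_{xx}+Vu+u^3=0$ has arbitrarily large $C^\infty$ vibrations of every period, Liouville periods included. The norm of $V$ can be as small as one likes, but the case $V=0$ is not covered.
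\end{abstract}

\section{Introduction}

Consider the evolution equation
\begin{equation}\label{eq}
u_{tt}+\Lambda u+Vu+f(u)=0,\qquad x\in[0,\pi]^d,\quad d\ge1,
\end{equation}
with Dirichlet boundary conditions. We identify $u$ with its extension which is odd and $2\pi$-periodic in each $x_i$, and smoothness refers to this extension. The operators $\Lambda$ and $V$ are defined by
\[
\Lambda e_j=\lambda_je_j,\qquad Ve_j=V_je_j,\qquad e_j(x):=\sin j_1x_1\cdots\sin j_dx_d,\qquad j\in\mathbb N^d ,
\]
where $\mathbb N=\{1,2,\dots\}$. We write $|j|:=\max_i|j_i|$. For $\lambda_j=j_1^2+\dots+j_d^2+\mu$, $\mu\ge0$, equation \eqref{eq} is the wave or Klein--Gordon equation. Plate equations and fractional dispersion laws are of the same form. The convolution potential $V$ is a customary source of parameters in KAM theory \cite{Bo2,EK}.

We make one assumption on the unperturbed equation and one on the potential.

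\begin{hyp}\label{h1}
One has $1\le\lambda_j\le C|j|^\nu$ for some $C,\nu>0$. The function $f$ is an odd real polynomial of degree $q$, and $f(u)=cu^3+O(u^5)$ with $c\ne0$.
\end{hyp}

\begin{hyp}\label{h2}
The $V_j$ are independent and uniformly distributed in $[0,\bar v]$, for some $\bar v\in(0,1]$.
\end{hyp}

In finite dimension, a non-resonant linear mode with non-zero twist continues to periodic orbits whose frequencies fill an interval. For \eqref{eq} the divisors $\lambda_j+V_j-\omega^2l^2$ vanish for a dense set of frequencies $\omega$. The extensions of Lyapunov's theorem by Kuksin \cite{K}, Wayne \cite{W} and Craig and Wayne \cite{CW} in dimension one, and those of \cite{Bo1,GP,BB2} in higher dimension, remove a neighbourhood of each resonance. They yield a Cantor set of frequencies, even when the potential is typical. This leaves open whether there are smooth solutions in the gaps. Section \ref{s2} is devoted to the following answer.

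\begin{theorem}\label{t1}
Assume Hypotheses \ref{h1} and \ref{h2}. For almost every $V$ and every $j_*\in\mathbb N^d$ there is $\e_0>0$ with the following property. For every $\omega>0$ such that $\omega^2=\lambda_{j_*}+V_{j_*}+\e\,\mathrm{sign}\,c$, with $0<\e\le\e_0$, equation \eqref{eq} has a $C^\infty$ solution of minimal period $2\pi/\omega$, and
\[
u(t,x)=(4/3)^{(d+1)/2}\sqrt{\e/|c|}\;\cos(\omega t)\,e_{j_*}(x)+O(\e)
\]
in every $C^k$ norm.
\end{theorem}

The order of the quantifiers is the point: the equation is fixed first, and then no frequency is excluded. No separation property of the $\lambda_j$ is needed.

A related and older question concerns the string
\begin{equation}\label{string}
u_{tt}-u_{xx}+\mu u+Vu+u^3=0,\qquad u(t,0)=u(t,\pi)=0 .
\end{equation}
For $\mu=0$ and $V=0$, Rabinowitz \cite{R} found non-trivial classical solutions of every period which is a rational multiple of $\pi$; see also \cite{BCN} and the survey \cite{Br}. For irrational multiples, smooth solutions are known under Diophantine conditions \cite{LS,BP,GMP,BB1}. Further families were obtained with computer assistance in \cite{AK}. The numerical work of Ficek and Maliborski \cite{FM1,FM2} suggests that solutions exist for all frequencies and relates the gaps to secondary branches. In Section \ref{s3} we show that every period is attained once a typical potential is added.

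\begin{theorem}\label{t2}
Let $\mu\ge0$ and assume Hypothesis \ref{h2}. For almost every $V$ there is $\omega_0$ such that, for every $\omega\ge\omega_0$, equation \eqref{string} has a $C^\infty$ solution of minimal period $2\pi/\omega$ with $C^{-1}\omega^{3/4}\le\max|u|\le C\omega^{3/4}$. In particular, for every $T>0$ it has arbitrarily large $C^\infty$ solutions of period $T$.
\end{theorem}

The proofs do not avoid resonances. Since $\omega$ is a single parameter, for typical $V$ one meets only one resonance at a time, and the equation for the resonant mode is then a non-degenerate cubic. Such an equation has a real root however small the divisor is.

Several ingredients come from earlier work. The use of a zero of odd order in place of an invertible linearisation is familiar from forced dissipative oscillators \cite{G,CFG}. The exclusion of double resonances for all values of a parameter goes back to multiscale analysis \cite{DK}. Our linear estimates are variants of those of Wegner \cite{We}, Minami \cite{M} and Aizenman and Molchanov \cite{AM}. Localisation theory was used to build periodic and quasi-periodic solutions of nonlinear lattices in \cite{AF,BW,LW}, always with parameters removed.

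\section{Proof of Theorem \ref{t1}}\label{s2}

We set up an iteration which will also serve in Section \ref{s3}. It contains a large parameter $\Theta$, and of the eigenvalues we assume only $1\le\lambda_j\le\Theta|j|^\nu$. The letter $C$ denotes constants independent of $\Theta$ and of the integer $A$ introduced below.

After rescaling time and setting $\tau=\omega^2$, we look for zeros of
\[
\F(\tau,u):=\tau u_{tt}+(\Lambda+V)u+f(u).
\]
Let $\HH\subset L^2(\mathbb T^{1+d})$ have as orthonormal basis the normalised functions $\psi_k\propto\cos(lt)\,e_j(x)$. Here the \emph{sites} $k=(l,j)$ have $l\ge1$ odd, and we write $j=j(k)$. The norm of $\HH$ is $\|\cdot\|$, its scalar product is extended bilinearly, and $w_k:=\la\psi_k,w\ra$. Fix $m:=2d+8$ and let $X$ and $Y$ be the subspaces of $\HH$ with the norms of $H^2_tH^m_x$ and $L^2_tH^m_x$. Then $\F$ is a polynomial map from the elements of $X$ of any given degree (defined next) to $Y$.

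Let $P_j$ project on the sites with second index $j$, and set $P_B:=\sum_{j\in B}P_j$ and $\Pi_N:=P_{\{|j|\le N\}}$. We say that $u$ has \emph{degree} $\le N$ if $u=\Pi_Nu$. For a point $p=(\tau,u)$ set $|p|:=|\tau|+|u|_X$ and
\[
L=L(p):=\tau\partial_t^2+\Lambda+V+T,\qquad T:=f'(u).
\]
If $u$ has degree $\le D$, then $P_jTP_i=0$ for $|i-j|>qD$.

Let $c_0$ be a small constant, depending on $d,q,\bar v$. A real point $p$ is \emph{admissible} if $3/4\le\tau\le\Theta$, $|u|_X\le\Theta$ and, for some $\sigma>0$ and $1\le R\le\Theta$, the following hold.
\begin{enumerate}
\item[(A1)] $\|P_jTP_i\|\le\sigma(1+|i-j|)^{-m}$ for all $i,j$, and $\sigma\le c_0\min\{\tau,R^6\}$.
\item[(A2)] Distinct elements of $\mathcal S:=\{j:|j|>\log\Theta,\ \min_l|\lambda_j-\tau l^2|\le2+\sigma/c_0\}$ are at distance at least $R$.
\item[(A3)] $\int_K|f''(u)|\ge\Theta^{-1}\rho^{2d+2}$ for every cube $K\subset\mathbb T^{1+d}$ of side $\rho\le\Theta^{-1}$.
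\end{enumerate}

\begin{rmk}\label{r1}
Condition (A3) holds if on each such cube one of the derivatives $\partial^\alpha f''(u)$, $\alpha\in\{0,1\}^{1+d}$, has modulus at least $4^{d+1}/\Theta$. To see this, integrate the corresponding finite difference of step $\rho/2$ over a cube of side $\rho/2$. The norm of $X$ controls these derivatives uniformly.
\end{rmk}

For each $j$ choose an $l$ minimising $|\lambda_j-\tau l^2|$, and call $(l,j)$ \emph{critical}. At all other sites $|\lambda_j+V_j-\tau l^2|\ge4\tau-1\ge2\tau$. Let $S$ project on the critical sites. Let $P'$ project on a space $\HH'$ spanned by some $\psi_k$ with $|j(k)|\le N$. Then $P'LP'$ is self-adjoint with compact resolvent, and for $w\in\HH'$
\begin{equation}\label{ell}
\|(1-S)w\|\le\|P'Lw\|+Cc_0\|w\|,\qquad |w|_X\le(\Theta N)^C\big(\|P'Lw\|+\|w\|\big).
\end{equation}

Usually $\HH'$ will be $\Pi_N\HH$ with at most one site $k$, the \emph{pivot}, removed. We then set $G:=(P'LP')^{-1}P'$. If there is a pivot, we define
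\begin{gather*}
\varphi:=\psi_k-GT\psi_k,\qquad g:=f''(u)\varphi^2,\qquad a_1:=\la\varphi,L\varphi\ra,\qquad a_2:=\la\varphi,g\ra,\\
a_3:=\la\varphi,f'''(u)\varphi^3\ra-3\la g,Gg\ra,\qquad \dot a:=\la\varphi,\varphi_{tt}\ra-\la g,Gu_{tt}\ra .
\end{gather*}
Note that $\varphi_k=1$ and $\Pi_NL\varphi=a_1\psi_k$.

In the next six lemmas $p$ is admissible, $u$ has degree $\le D$, and $\log\Theta\le D\le N$. Moreover $0<\beta,\zeta\le(\Theta N)^{-1}$, and pivots satisfy $l\le1/\beta$. Probabilities refer to the $V_j$ with $|j|>D$, while $p$ and the other $V_j$ are fixed.

\begin{lemma}\label{weg}
Let $\HH'$ be spanned by any set of sites with $|j|\le N$, and let $\psi_k\in\HH'$ with $|j(k)|>D$. The probability that there is a unit vector $w\in\HH'$ with $\|P'Lw\|\le\gamma$ and $|w_k|\ge\theta$ is at most $C\gamma/\theta^2$.
\end{lemma}

\begin{proof}
Write $L'=P'LP'$. The Cauchy--Schwarz inequality gives
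\[
w_k^2\le2\gamma^2\la\psi_k,(L'^2+\gamma^2)^{-1}\psi_k\ra=2\gamma\,\mathrm{Im}\la\psi_k,(L'-i\gamma)^{-1}\psi_k\ra .
\]
We use spectral averaging \cite{CH}: if $H$ is self-adjoint, $P$ is an orthogonal projection and $\psi=P\psi$ is a unit vector, then $\int_{\mathbb R}\mathrm{Im}\la\psi,(H+vP-i\gamma)^{-1}\psi\ra\,dv\le\pi$. Apply this with $v=V_{j(k)}$ and use Chebyshev's inequality.
\end{proof}

\begin{lemma}\label{min}
Let $\gamma\le10^{-6}$. The probability that there is a two-dimensional subspace of $\Pi_N\HH$ on which $\|\Pi_NLw\|\le\gamma\|w\|$ and $\|\Pi_Dw\|\le\|w\|/100$ is at most $CN^C\gamma^2$.
\end{lemma}

The proof is given in Appendix \ref{aa}.

Set $\ell:=\lceil D\,|\log\zeta|^{3/2}\rceil$, so that $\ell\ge2qD$. We call $p$ \emph{$(D,N,\zeta)$-localised} if, whenever $D+2\ell<|j|\le N-2\ell$ and $w\in X$ satisfies $P_iLw=0$ for $|i-j|\le2\ell$, one has $|P_jw|_X\le\zeta|w|_X$. This property involves only the $V_j$ with $|j|\le N$.

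\begin{lemma}\label{loc}
The point $p$ is $(D,N,\zeta)$-localised with probability at least $1-\zeta$.
\end{lemma}

The proof is given in Appendix \ref{ab}.

\begin{lemma}\label{cut}
Let $p$ be $(D,N',\zeta)$-localised for some $N'\ge N$, and let $\|G\|\le1/\beta$.

\emph{(i)} Let $D\le K\le N-8\ell$, and suppose that there is no pivot with $K<|j(k)|\le K+8\ell$. Then $|(1-\Pi_{K+4\ell})G\Pi_Ky|_X\le\beta^{-C}\zeta\|y\|$ for all $y$.

\emph{(ii)} If $D+10\ell\le|j(k)|\le N-10\ell$ and $B:=\{j:|j-j(k)|\le4\ell\}$, then $|(1-P_B)\varphi|_X\le\beta^{-C}\zeta$.
\end{lemma}

\begin{proof}
In (i) let $w=G\Pi_Ky$ and $P=\Pi_{K+4\ell}$. In (ii) let $w=\varphi$ and $P=P_B$. In both cases $(1-P)w\in\HH'$ and $(1-P)P'Lw=0$, so that $(1-P)w=G[P,T]w$. The commutator involves only the $P_jw$ with $j$ within distance $qD$ of the boundary of the range of $P$. Localisation applies to all these $j$, and \eqref{ell} concludes the proof.
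\end{proof}

\begin{lemma}\label{cub}
Let $100\ell\le|j(k)|\le N/3$ and $\zeta\le\theta$. The probability that $p$ is $(D,N,\zeta)$-localised and that $\|G\|\le1/\beta$, $|a_1|\le\theta$ and $|a_3|\le\theta$ is at most $\beta^{-C}\theta^2$.
\end{lemma}

The proof is given in Appendix \ref{ac}. The next statement is the Lyapunov--Schmidt reduction. If there is no pivot, the variable $z$ is absent.

\begin{lemma}\label{ls}
There is $C_1$ such that the following holds at $p=p_0=(\tau_0,u_0)$ if $\|G(p_0)\|\le1/\beta$ and $|\F(p_0)|_Y\le\beta^{C_1}$.

\emph{(i)} Within distance $\beta^{C_1}$ of $p_0$ one has $\|G\|\le2/\beta$, and $a_1,a_2,a_3,\dot a$ are Lipschitz with constant $\beta^{-C}$.

\emph{(ii)} For complex $|\tau-\tau_0|,|z|\le\beta^{C_1}$ there is a holomorphic function $U(\tau,z)\in u_0+z\psi_k+\HH'$, real for real arguments, such that $P'\F(\tau,U)=0$ and
\[
|U-u_0|_X\le\beta^{-C}\big(|\tau-\tau_0|+|z|+|\F(p_0)|_Y\big).
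\]

\emph{(iii)} If $u$ has degree $\le N$, $|(\tau,u)-p_0|\le\beta^{C_1}$ and $z=(u-u_0)_k$, then $|u-U(\tau,z)|_X\le\beta^{-C}|P'\F(\tau,u)|_Y$.

\emph{(iv)} The function $F:=\la\psi_k,\F(\tau,U)\ra$ is bounded by $\beta^{-C}$. Its derivatives $F_z,F_{zz},F_{zzz},F_{z\tau}$ equal $a_1,a_2,a_3,\dot a$ at the point $(\tau,U)$.
\end{lemma}

\begin{proof}
By \eqref{ell}, $G$ maps $Y$ to $X$ with norm at most $\beta^{-C}$. A Neumann series gives (i). The function $y=U-u_0$ is a fixed point of
\begin{equation}\label{fix}
\Phi(y):=z\varphi-G\big[\F(p_0)+(\tau-\tau_0)(u_0+y)_{tt}+f(u_0+y)-f(u_0)-f'(u_0)y\big],
\end{equation}
where $G$ and $\varphi$ are evaluated at $p_0$. On the ball $|y|_X\le\rho\le1$ the map $\Phi$ has Lipschitz constant at most $\beta^{-C}(|\tau-\tau_0|+\rho)$. This gives (ii) and (iii).

For (iv), differentiate $\Pi_N\F(\tau,U)=F\psi_k$. One finds $U_z=\varphi$, $U_{zz}=-Gg$ and $U_\tau=-GU_{tt}$. Then pair the derivatives of the identity with $\varphi$, using that $\la\varphi,Lw\ra=0$ for $w\in\HH'$.
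\end{proof}

We now fix the scales. Let $A$ be an integer, large compared with the constants $C$, and let $\Theta$ be large depending on $A$. For $n\ge0$ set
\begin{gather*}
\delta_{-1}:=\Theta^{-1},\qquad\delta_n:=\delta_{n-1}^{20A^6},\qquad\eta_n:=\delta_{n+1}^2,\qquad\zeta_n:=\delta_{n+1}^4,\\
N_{-1}:=\lceil\log^2\Theta\rceil,\qquad M_n:=\lceil\log^2\delta_n\rceil,\qquad N_n:=N_{n-1}M_n^7,\qquad K_{n,i}:=N_{n-1}M_n^i .
\end{gather*}
Since $\log N_{n+1}=O(n^2+(n+1)\log\log\Theta)$, any fixed power of $N_{n+1}$ is $o(2^{-n}/\delta_{n-1})$ as $n+\Theta\to\infty$.

A \emph{chart of generation $n$} consists of an admissible centre $p_0=(\tau_0,u_0)$, a number
\[
\beta\in\mathcal B_n:=\{\delta_{n-1}^{A},\ \delta_{n-1}^{A^4},\ \delta_{n-1}^{5A^5}\},
\]
and at most one pivot $k=(l,j)$ with $|j|\le N_n$ and $l\le1/\beta$. With $r:=\beta^A$ and $N=N_n$, we require the following.
\begin{enumerate}
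\item[(C1)] $|\F(p_0)|_Y\le\delta_n^2$. For some $D_0\in[\log\Theta,N_{n-1}]$, $u_0$ has degree $\le D_0$ and $p_0$ is $(D_0,N_n,\zeta_n)$-localised.
\item[(C2)] $\|G(p_0)\|\le1/\beta$.
\item[(C3)] If there is a pivot and $|j(k)|\le K_{n,4}$, then $|a_1|,|a_2|\le r^4$ and $|a_3|,|\dot a|\ge\beta$ at $p_0$.
\end{enumerate}
In the situation of (C3) we call the chart \emph{active} and set $D:=K_{n,5}$. Otherwise we set $D:=K_{n,2}$. The \emph{interval} of the chart is $I:=[\tau_0-r^4,\tau_0+r^4]$. Note that $r^4\ge\delta_n$ and $\beta^{-C}\le\delta_n^{-1}$. The functions $U$ and $F$ of a chart are those of Lemma \ref{ls}.

\begin{lemma}\label{tail}
Let $|\tau-\tau_0|,|z|\le2r$ be complex, with $z=0$ if the chart is not active. Then $|(1-\Pi_D)U|_X\le\beta^{-C}\zeta_n$. Moreover $|\F(\tau,\Pi_DU)-F\psi_k|_Y\le\eta_n$, where the term $F\psi_k$ is omitted if the chart is not active.
\end{lemma}

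\begin{proof}
The map \eqref{fix} sends the ball $|y|_X\le r^{1/2}$ into the ball of half that radius, with Lipschitz constant at most $r^{1/4}$. Let $K=K_{n,4}$ if the chart is active, and $K=K_{n,1}$ otherwise. The length $\ell$ in (C1) is at most $K/1000$. Set $y_0=0$ and $y_{i+1}=\Pi_{(q+1)^{i+1}K}\Phi(y_i)$.

As long as $(q+1)^{i+1}K\le D$, Lemma \ref{cut}(i) gives $|y_{i+1}-\Phi(y_i)|_X\le\beta^{-C}\zeta_n$. Hence $|y_i-(U-u_0)|_X\le r^{i/4}+2\beta^{-C}\zeta_n$. A number of steps depending only on $A$ makes $r^{i/4}\le\zeta_n$. These steps are allowed because $D/K=M_n$ is large.

For the last claim, note that $\F(\tau,\Pi_DU)$ has degree $\le qD\le N_n$. If the chart is not active, this degree is also less than $K_{n,4}$, so there is no component at the pivot.
\end{proof}

Define
\[
\CC(p_0,\beta,D):=\big\{(\tau,u)\text{ real}:\ \tau\in I,\ u=\Pi_Du,\ |u-u_0|_X\le r^{1/2},\ |\F(\tau,u)|_Y\le\eta_n\big\}.
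\]

\begin{rmk}\label{r2}
For given $p_0,\beta,D$, this set depends only on the $V_j$ with $|j|\le D$, although being a chart is a condition on all $V_j$ with $|j|\le N_n$. The variables in between will be used again at the next generation.
\end{rmk}

In the next three lemmas we write
\[
\delta:=\delta_n,\quad\delta':=\delta_{n+1},\quad N:=N_n,\quad N':=N_{n+1},
\]
\[
s:=\delta^{12A^2},\quad\gamma:=\delta^{A^3},\quad h:=\delta^{A^4},\quad\kappa:=\delta^{5A^5},
\]
and we assume that all points of $\CC$ are admissible. Given a chart, let $\HH^\circ:=\Pi_N\HH$ if it is active, and $\HH^\circ:=\HH'$ otherwise. Let $P^\circ$ be the corresponding projection, and $G^\circ:=(P^\circ LP^\circ)^{-1}P^\circ$.

\begin{lemma}\label{str}
For every chart of generation $n$ the following hold.

\emph{(i)} For $\delta'\le\rho\le\delta$, the set $\CC$ contains a $\rho$-net with at most $\delta^{-1}\rho^{-5/3}$ points.

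\emph{(ii)} For each $\tau\in I$ there is $p(\tau)=(\tau,\Pi_DU(\tau,z))\in\CC$, with $|z|\le r$, of one of two kinds. Either $\|G^\circ(p(\tau))\|\le s^{-2}$, and we call $\tau$ \emph{regular}. Or the chart is active, $|F_z|\le s$ and $|F_{zz}|\le s^{2/5}$ at $(\tau,z)$, and we call $\tau$ \emph{singular}.

\emph{(iii)} Any two singular values of $\tau$ differ by at most $s^{1/3}$.
\end{lemma}

\begin{proof}
By Lemma \ref{ls}(iii), each point of $\CC$ is within $\beta^{-C}\eta_n$ of a point $(\tau,U(\tau,z))$ with $|z|\le r^{1/2}$. If the chart is not active, then $z=0$ and (i) follows. In this case we take $z=0$ in (ii), and every $\tau$ is regular.

Let the chart be active. By (C3) and Lemma \ref{ls},
\begin{gather*}
|F_{zzz}|,|F_{z\tau}|\ge\beta/2\quad\text{for }|\tau-\tau_0|,|z|\le2r^{1/2},\\
|F|,|F_z|,|F_{zz}|\le r^{7/2}\quad\text{on }I\times\{0\}.
\end{gather*}
The points of $\CC$ correspond to points where $|F|\le\beta^{-C}\eta_n$. A grid square of side $\varrho\ge\eta_n$ containing such a point lies in $\{|F|\le\beta^{-C}\varrho\}$. By the bound on $F_{zzz}$, this set has area at most $\beta^{-C}\varrho^{1/3}$. So there are at most $\beta^{-C}\varrho^{-5/3}$ such squares. Taking $\varrho=\beta^C\rho$ proves (i).

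Fix $\tau\in I$ and suppose $F_{zzz}>0$, the other case being symmetric. Both $F$ and $F_{zz}$ are negative at $z=-r$ and positive at $z=r$. Let $z_*$ be the zero of $F_{zz}$. If $F(z_*)\le0$, choose a root $z\in[z_*,r)$ of $F$. Then
\[
0\le F(z)-F(z_*)=F_z(z)(z-z_*)-\int_{z_*}^zF_{zz}(y)(y-z_*)\,dy ,
\]
so that $|F_z(z)|\ge\beta(z-z_*)^2/6$. If $F(z_*)>0$, a root in $(-r,z_*)$ satisfies the same bound. In both cases
\[
F_{zz}^2\le\beta^{-C}|F_z|
\]
at the chosen root, and $p(\tau)\in\CC$ by Lemma \ref{tail}. If $|F_z|\le s$, then $\tau$ is singular. Otherwise the Schur complement formula $G^\circ=G+a_1^{-1}\varphi\otimes\varphi$ shows that $\tau$ is regular. This proves (ii).

Finally, apply the mean value theorem to $F_z$ and to $F_{zz}$ between two singular points. On the box $I\times[-r,r]$ one has $|F_{zz}|\le r^{1/2}$. So the resulting linear system for the increments of $\tau$ and $z$ has determinant at least $\beta^2/8$ in modulus, and entries bounded by $\beta^{-C}$. The increments are thus at most $\beta^{-C}s^{2/5}\le s^{1/3}$.
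\end{proof}

\begin{lemma}\label{reg}
Fix $p_0$, $\beta\in\mathcal B_n$, $D\in\{K_{n,2},K_{n,5}\}$ and the $V_j$ with $|j|\le D$. Suppose that $\CC$ has nets $\Net_\gamma,\Net_h,\Net_{\delta'}$ as in Lemma \ref{str}(i), and fix them. Outside an event of probability at most $\delta^7$ the following holds. For every chart with data $p_0,\beta,D$, each regular $\tau$ lies in the interval of a chart of generation $n+1$ centred in $\Net_{\delta'}$.
\end{lemma}

\begin{proof}
Let $K:=DM_n$. The length $\ell$ associated with $D$ and $\zeta_{n+1}$ is at most $K/1000$. We work in $\Pi_{N'}\HH$ and exclude four events, in which $k$ ranges over the sites with $K<|j|\le N'$ and $l\le\delta^{-1}$.
\begin{enumerate}
\item[(E1)] Some point of $\Net_h\cup\Net_{\delta'}$ is not $(D,N',\zeta_{n+1})$-localised.
\item[(E2)] At some point of $\Net_\gamma$ the event of Lemma \ref{min} occurs with $\gamma^{9/10}$ in place of $\gamma$.
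\item[(E3)] At some point of $\Net_h$, for some $k$, there is a unit vector $w$ with $\|\Pi_{N'}Lw\|\le h^{9/5}$ and $|w_k|\ge h^{1/100}$.
\item[(E4)] At some point of $\Net_h$, for some pivot with $|j(k)|\le N'/3$, the event of Lemma \ref{cub} occurs with $\gamma^2/2$ in place of $\beta$ and $\theta=h^{9/10}$.
\end{enumerate}
By Lemmas \ref{loc}, \ref{min}, \ref{weg} and \ref{cub}, their probabilities are at most
\[
\delta'^{-2}\zeta_{n+1},\qquad\delta^{-C}\gamma^{9/5-5/3},\qquad\delta^{-C}h^{9/5-1/50-5/3},\qquad\gamma^{-C}h^{9/5-5/3}.
\]
Since $h=\gamma^A$, the sum is less than $\delta^7$.

Let $\tau$ be regular, and take $p\in\Net_{\delta'}$ within $\delta'$ of $p(\tau)$. Then $p$ satisfies (C1) at generation $n+1$, and the interval of any chart of that generation centred at $p$ contains $\tau$. Also $\|G^\circ(p)\|\le2s^{-2}$. Unless otherwise stated, operators are now evaluated at $p$.

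\emph{Step 1: almost null vectors lie beyond $K$.} Let $w\in\Pi_{N'}\HH$ be a unit vector with $\|\Pi_{N'}Lw\|\le\gamma$. Then
\[
P^\circ w=G^\circ Lw-G^\circ T(1-P^\circ)w .
\]
The vector $(1-P^\circ)w$ is supported in $|j|>DM_n^2$, so that $\Pi_{2K}T(1-P^\circ)w=0$. Lemma \ref{cut}(i) and the symmetry of $G^\circ$ give $\|\Pi_KG^\circ(1-\Pi_{2K})\|\le s^{-C}\zeta_{n+1}$. Hence
\begin{equation}\label{out}
\|\Pi_Kw\|\le2s^{-2}\gamma+s^{-C}\zeta_{n+1}\le1/100 .
\end{equation}

\emph{Step 2: choice of the pivot.} The operator $\Pi_{N'}L\Pi_{N'}$ has at most one eigenvalue in $[-\gamma,\gamma]$, counted with multiplicity. Otherwise \eqref{ell} and \eqref{out} would give (E2) at the nearest point of $\Net_\gamma$. If it has no eigenvalue in $[-\kappa,\kappa]$, then $p$ is the centre of a chart with parameter $\kappa$ and no pivot.

Suppose instead that $\chi$ is a unit eigenvector with eigenvalue $E$, $|E|\le\kappa$. By \eqref{ell} and \eqref{out} there is a critical site $k$ with $|j(k)|>K$ and $|\chi_k|\ge N'^{-d/2}/2$. We take it as pivot.

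Let $w\in\HH'$ and $\Pi_{N'}Lw=y+b\psi_k$ with $y\in\HH'$. Pairing with $\chi$ gives $|b|\le(\|y\|+\kappa\|w\|)/|\chi_k|$. The component $w^\perp$ of $w$ orthogonal to $\chi$ satisfies $\|w^\perp\|\le(\|y\|+|b|)/\gamma$. Since $w_k=0$, we have $\|w\|\le2\|w^\perp\|/|\chi_k|$. Together these give $\|G\|\le\gamma^{-2}$. Moreover $a_1\chi_k=E\la\varphi,\chi\ra$, so that
\[
|a_1(p)|\le\gamma^{-C}\kappa\le h^{4A}.
\]

\emph{Step 3: the cubic.} We claim that $p$, the parameter $h$ and the pivot $k$ form a chart. It remains to check $a_2,a_3,\dot a$ when $|j(k)|\le K_{n+1,4}$.

By Lemma \ref{cut}(ii) we may replace $\varphi$ by $P_B\varphi$ in $a_2$, with an error $\gamma^{-C}\zeta_{n+1}$. In a coordinate direction where $|j(k)|$ is attained, all frequencies of $(P_B\varphi)^3$ have modulus at least $|j(k)|-12\ell>qD$. So $\int f''(u)(P_B\varphi)^3=0$, and $|a_2|\le h^{4A}$.

Take $p_1=(\tau_1,u_1)\in\Net_h$ within $h$ of $p$, and apply Lemma \ref{ls} at $p$ with parameter $\gamma^2$. Then $|a_1(p_1)|\le\gamma^{-C}h\le h^{9/10}$. Since (E4) does not occur, $|a_3(p_1)|>h^{9/10}$, and therefore $|a_3(p)|\ge h$.

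Since (E3) does not occur for the normalisation of $\varphi(p_1)$, we have $|a_1(p_1)|>h^{9/5}$. The functions at $p$ and $p_1$ have degree $\le D<|j(k)|$. So by Lemma \ref{ls}(iii) both points lie within $\gamma^{-C}\eta_n$ of the curve $\tau\mapsto(\tau,U(\tau,0))$ constructed at $p$. Taylor's formula for $F_z(\tau,0)$ gives
\[
h^{9/5}<|a_1(p_1)|\le|a_1(p)|+h|\dot a(p)|+\gamma^{-C}h^2 .
\]
Hence $|\dot a(p)|\ge h$.
\end{proof}

\begin{lemma}\label{sing}
Fix the $V_j$ with $|j|\le N$, and an active chart with a singular value $\tau_1$. Outside an event of probability at most $\delta^7$, the point $p=p(\tau_1)$ is the centre of a chart of generation $n+1$ whose interval contains all the singular values.
\end{lemma}

\begin{proof}
We keep the pivot $k$ and take the parameter $\delta^A$. The new interval has half-length $\delta^{4A^2}=s^{1/3}$, which suffices by Lemma \ref{str}(iii). By Lemma \ref{loc}, (C1) holds with $D_0=N$, except with probability $\zeta_{n+1}$.

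If (C2) fails, there is a unit vector $w\in\Pi_{N'}\HH$ with $w_k=0$ such that $\Pi_{N'}Lw$ has norm at most $\delta^A$ off the pivot. The old operator $G$ has norm at most $2/\beta$ at $p$, and $\Pi_Nw=GLw-GT(1-\Pi_N)w$. Hence $\|(1-\Pi_N)w\|\ge\delta^C$. By \eqref{ell}, $|w_{k'}|\ge\delta^C$ at some site with $N<|j|\le N'$ and $l\le\delta^{-C}$. By Lemma \ref{weg} this has probability at most $\delta^{A-C}$.

Let $\tilde U,\tilde F$ be given by Lemma \ref{ls} at $p$ in the larger space, and let $z_1$ be the root which defines $p$. For complex $|\tau-\tau_1|,|z|\le\delta^{A^2}$, Lemma \ref{tail} and Lemma \ref{ls}(iii) give
\[
|\tilde U(\tau,z)-\Pi_DU(\tau,z_1+z)|_X+|\tilde F(\tau,z)-F(\tau,z_1+z)|\le\delta^{-CA}\eta_n .
\]
By Cauchy's estimates, the derivatives of order at most three of $\tilde F$ at $(\tau_1,0)$ and of $F$ at $(\tau_1,z_1)$ differ by less than $s$. So at $p$ we have $|a_1|,|a_2|\le s^{1/3}$ and $|a_3|,|\dot a|\ge\beta/4\ge\delta^A$. This is (C3).
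\end{proof}

\begin{prop}\label{main}
Let $Z_0$ be a set of at most $\delta_0^{-3}$ real points, depending only on the $V_j$ with $|j|\le N_{-1}$. Suppose that each $p_0=(\tau_0,u_0)\in Z_0$ has degree $\le N_{-1}$ and satisfies $|\F(p_0)|_Y\le\delta_0^2$, and that all real points within $1/\Theta$ of it are admissible. Then the following holds outside an event of probability at most $\delta_0$.

If $p_0\in Z_0$, $\|(\Pi_{N_0}L(p_0)\Pi_{N_0})^{-1}\|\le\Theta^A$ and $|\tau-\tau_0|\le\delta_0$, then $\F(\tau,\cdot)$ has a zero $u\in C^\infty$. For every $b$, the norm of $u-u_0$ in $H^2_tH^b_x$ is $O(1/\Theta)$.
\end{prop}

\begin{proof}
We construct sets $Z_n$ of at most $\delta_n^{-3}$ points, of degree $\le N_{n-1}$, which depend only on the $V_j$ with $|j|\le N_{n-1}$. Given $Z_n$, we put two kinds of points into $Z_{n+1}$.

First, for each $p_0\in Z_n$ and each of the six pairs $(\beta,D)$ for which the three nets of Lemma \ref{reg} exist, we choose these nets in a way that depends only on the $V_j$ with $|j|\le D$. This is possible by Remark \ref{r2}. We add $\Net_{\delta_{n+1}}$ to $Z_{n+1}$.

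Second, for each chart centred in $Z_n$ which has singular values, we add one point $p(\tau_1)$ as in Lemma \ref{sing}. There are at most $\delta_n^{-1}$ pairs $(\beta,k)$ for each centre.

The choices can be made universally measurable by the Jankov--von Neumann theorem. The set $Z_{n+1}$ has the required properties. Each set $\CC$ lies within $\delta_{n-1}^2$ of its centre, so all the points that occur are within $1/\Theta$ of $Z_0$ and are admissible.

By Fubini's theorem, the exceptional events of Lemmas \ref{reg} and \ref{sing} at generation $n$ have total probability at most $\delta_n^2$. We exclude them for all $n$. We also exclude the event, of probability at most $\delta_0^{-3}\zeta_0$, that some point of $Z_0$ is not $(N_{-1},N_0,\zeta_0)$-localised.

Now $p_0$ is the centre of a chart of generation $0$, with $\beta=\Theta^{-A}$ and no pivot, whose interval contains $\tau$. By Lemmas \ref{str}, \ref{reg} and \ref{sing} there are charts of all generations whose intervals contain $\tau$. Their centres $p_n=(\tau_n,u_n)\in Z_n$ satisfy $|p_{n+1}-p_n|\le\delta_{n-1}^2$.

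Since $u_{n+1}-u_n$ has degree $\le N_n$, the sequence converges in every $H^2_tH^b_x$, with the stated bound. We have $\tau_n\to\tau$ and $\F(p_n)\to0$, so the limit is a solution. The equation then gives smoothness in $t$.
\end{proof}

We can now prove Theorem \ref{t1}. Fix $j_*$, and set $\tau_*:=\lambda_{j_*}+V_{j_*}$ and $\psi:=\psi_{(1,j_*)}$. Let $\e$ be a small power of $1/2$ and let $\Theta=1/\e$. We treat the values of $\tau$ with $\e\le(\tau-\tau_*)\,\mathrm{sign}\,c\le2\e$.

Except with probability $C\e^{1/4}N_0^d$, one has
\begin{equation}\label{nr}
|\lambda_j+V_j-\tau_*l^2|\ge\e^{1/4}\qquad\text{for }(l,j)\ne(1,j_*),\ |j|\le N_0 .
\end{equation}
Here $N_0$ is bounded by a power of $|\log\e|$. If \eqref{nr} fails for some $|j|\le N_{-1}$, let $Z_0$ be empty. Otherwise $\mathcal D:=\tau\partial_t^2+\Lambda+V$ is invertible on the functions of degree $\le N_{-1}$ orthogonal to $\psi$, and its inverse has norm at most $\e^{-1/3}$ from $Y$ to $X$.

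Let $P^\perp$ project on $\psi^\perp$. For $\alpha=O(\sqrt\e)$ define
\[
w_0:=0,\qquad w_{i+1}:=-\mathcal D^{-1}P^\perp f(\alpha\psi+w_i).
\]
Then $w_i$ has degree $\le q^i|j_*|$ and $|w_i|_X\le C\e^{7/6}$, and the iteration contracts by a factor $C\e^{2/3}$. After a number $i$ of steps depending only on $A$, the function $u_0:=\alpha\psi+w_i$ satisfies $|P^\perp\F(\tau,u_0)|_Y\le\delta_0^2$. The remaining equation reads
\[
(\tau_*-\tau)\alpha+c\,\alpha^3\textstyle\int\psi^4+O(\e^{13/6})=0 .
\]
By continuity it has a root $\alpha=\alpha_0(1+O(\e^{2/3}))$, where $\alpha_0^2=(\tau-\tau_*)/(c\int\psi^4)$. Let $Z_0$ consist of the resulting points, with $\tau$ in a grid of step $\delta_0$.

All real points within $\e$ of $Z_0$ are admissible, with $\sigma=C\e$ and $R=1$. For (A3) use Remark \ref{r1} and the fact that $f''(u)=6c\alpha_0\psi+O(\e)$ in $X$.

Under \eqref{nr}, the block of $\Pi_{N_0}L\Pi_{N_0}$ orthogonal to $\psi$ has inverse of norm $O(\e^{-1/4})$. The off-diagonal blocks are $O(\e)$, and $\la\psi,L\psi\ra=2(\tau-\tau_*)+o(\e)$. So the inverse of the whole operator is $O(1/\e)$.

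Proposition \ref{main} now gives a solution $u=\alpha_0\psi+O(\e)$ for every $\tau$ in our range, except with probability $C\e^{1/4}N_0^d+\delta_0$. Higher time derivatives are estimated by differentiating the equation. The period is minimal because $\la\psi,u\ra\ne0$. The exceptional probabilities are summable over the dyadic values of $\e$, and there are countably many $j_*$. The Borel--Cantelli lemma completes the proof.

\section{Proof of Theorem \ref{t2}}\label{s3}

For a large integer $n$ we look for solutions of \eqref{string} of the form $u(\omega t,nx)$, with
\[
\tau=\omega^2=n^2(1+\e),\qquad n^{-1/2}\le\e\le2n^{-1/2}.
\]
As $n$ varies, these intervals of $\tau$ cover a half-line. We are in the setting of Section \ref{s2}, with $d=1$, $\lambda_j=n^2j^2+\mu$, multipliers $V_{nj}$, and $\Theta=n^3$. Writing $u=n\sqrt\e\,y$, the equation becomes
\begin{equation}\label{sc}
\Big(\frac{j^2-l^2}{\e}-l^2+\frac{\mu+V_{nj}}{\e n^2}\Big)y_k+(y^3)_k=0,\qquad k=(l,j).
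\end{equation}
In the limit $\e\to0$ only the sites with $l=j$ survive. So $y=\xi(t+x)-\xi(t-x)$, where $\xi$ is a series in $\sin l\theta$ with $l$ odd, and
\begin{equation}\label{lim}
\xi''+3\la\xi^2\ra\xi+\xi^3=0 .
\end{equation}
Here $\la\cdot\ra$ denotes the average. Non-degenerate solutions of \eqref{lim} are well known \cite{BP,GMP}. We include a short proof for our symmetry class.

\begin{lemma}\label{base}
Equation \eqref{lim} has an analytic solution $\xi$ in the above class, positive on $(0,\pi)$, at which the linearised equation has only the zero solution in that class.
\end{lemma}

\begin{proof}
Along the periodic orbits of $\xi''+\xi+\xi^3=0$ the mean square takes all positive values. Choose an orbit with mean square $1/3$, and rescale it by $\xi\mapsto a\xi(a\,\cdot)$ to minimal period $2\pi$. With a suitable phase this gives a solution of \eqref{lim} in the class, positive on $(0,\pi)$.

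Let $\lambda=3\la\xi^2\ra$ and $b=\max\xi$. Then $\xi'^2=(b^2-\xi^2)(\lambda+(b^2+\xi^2)/2)$. Since the period is $2\pi$, it follows that $\lambda+b^2/2\le1$.

The linearised equation has the quadratic form
\[
\mathcal Q(w)=\la w'^2-(\lambda+3\xi^2)w^2\ra-6\la\xi w\ra^2,
\]
and $\mathcal Q(\xi)<0$. The operator $-\partial^2-\lambda-\xi^2$ annihilates $\xi$, and its second eigenvalue in the class is at least $9-\lambda-b^2>0$. Hence, for $w\perp\xi$,
\[
\mathcal Q(w)\ge(9-\lambda-3b^2)\la w^2\ra\ge3\la w^2\ra .
\]
A form which is negative on $\xi$ and positive definite on $\xi^\perp$ has trivial kernel.
\end{proof}

Let $y_*:=\xi(t+x)-\xi(t-x)$. Fix $\varsigma>0$ such that $y_*$ belongs to the algebra with norm $\sum_k e^{\varsigma(l+j)}|y_k|$. For $j\le N_0$, which is bounded by a power of $\log n$, the coefficients in \eqref{sc} with $l\ne j$ have modulus at least $1/(2\e)$.

Divide the equations with $l=j$ by $-l^2$, and the others by their coefficients. The resulting system, truncated at $j\le N_{-1}$, tends to \eqref{lim} as $n\to\infty$. The linearisation of the limit system at $y_*$ is the identity plus a compact operator, and it is invertible by Lemma \ref{base}.

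By the implicit function theorem, the truncated system has a solution $y=y_*+o(1)$ in the algebra. It depends only on the multipliers with $j\le N_{-1}$. For $u_0=n\sqrt\e\,y$ we have
\[
|\F(\tau,u_0)|_Y\le\Theta^Ce^{-\varsigma N_{-1}/2}\le\delta_0^2 .
\]
Let $Z_0$ consist of these points, with $\tau$ in a grid of step $\delta_0$.

Consider $(\e n^2)^{-1}\Pi_{N_0}L\Pi_{N_0}$ at such a point. Its block with $l\ne j$ has inverse $O(\e)$, and its off-diagonal blocks are bounded. Its block with $l=j$ is, up to $o(1)$, a Galerkin truncation of the invertible operator of Lemma \ref{base}, and so has bounded inverse. Thus $\|(\Pi_{N_0}L\Pi_{N_0})^{-1}\|\le1$ for $n$ large.

It remains to check that the real points within $1/\Theta$ of $Z_0$ are admissible. Condition (A1) holds with $\sigma=Cn^{3/2}$ and $R=n^{1/2}/5$.

For (A2), put $\varpi=\sqrt{1+\e}$. If $j\in\mathcal S$, then $|j-\varpi l|\le C\e/j$ for some $l$. Two distinct elements $j,j'\in\mathcal S$ therefore give
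\[
|(j-j')-\varpi(l-l')|\le C\e/\log\Theta\le\e/4 .
\]
In particular $l\ne l'$. If $|l-l'|\le1/(2\e)$, then the distance of $\varpi(l-l')$ from the integers is $(\varpi-1)|l-l'|\ge\e/3$, which is a contradiction. So $|l-l'|>1/(2\e)$, and $|j-j'|\ge R$.

For (A3), by Remark \ref{r1} it is enough to show that $y_*,\partial_ty_*,\partial_xy_*,\partial_t\partial_xy_*$ have no common zero. If the first three vanish at $(t,x)$, then $\xi'(t\pm x)=0$ and $\xi(t+x)=\xi(t-x)=\pm\max\xi$. Hence $\partial_t\partial_xy_*=2\xi''(t+x)\ne0$.

Proposition \ref{main} now applies. Except with probability $\delta_0\le n^{-3}$, every $\tau$ in the $n$-th interval carries a smooth solution $u=n\sqrt\e\,(y_*+o(1))$. Its amplitude is of order $n^{3/4}$, and its period is minimal because $(y_*)_{(1,1)}\ne0$. The Borel--Cantelli lemma gives the first assertion. For the second one, take $\omega=2\pi i/T$ with $i$ a large integer.

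\section{Comments}

The proofs rest on a count of dimensions. Lemma \ref{str}(i) shows that the approximate solutions behave like a set of dimension at most $5/3$. A double resonance (Lemma \ref{min}) and a resonance with vanishing cubic coefficient (Lemma \ref{cub}) both have codimension two, so almost surely neither occurs. Simple resonances have codimension one and cannot be avoided, and Lemma \ref{str}(ii) solves the equation at them.

We close with two limitations.
\begin{enumerate}
\item The potential can be arbitrarily small in operator norm, but the $V_j$ do not tend to zero, and $V=0$ is not covered. The most delicate use of the randomness is in Lemma \ref{cub}. Without it, we cannot rule out that the response of the lower modes cancels the cubic coefficient of a resonant mode.
\item The root selected in Lemma \ref{str} can jump as $\tau$ varies. So we do not claim that the solutions depend continuously on $\omega$. Nor do we claim that they are unique or analytic.
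\end{enumerate}

\appendix

\section{Proof of Lemma \ref{min}}\label{aa}

Let $w^1,w^2$ be an orthonormal basis of a subspace as in the statement. Let $x_j\in\mathbb R^2$ collect their components at the critical site with index $j$, and set $y_j^2:=\sum_{a}\|P_j(1-S)w^a\|^2$. By \eqref{ell}, $\sum_jy_j^2\le2\cdot10^{-10}$ if $c_0$ is small.

Call $j$ \emph{good} if $|j|>D$, $y_j\le|x_j|/1000$ and $|x_j|\ge N^{-d/2}/100$. For every unit vector $e\in\mathbb R^2$,
\[
\sum_{j\text{ good}}(x_j\cdot e)^2\ge0.99,\qquad\text{while}\qquad\sum_j|x_j|^2\le2 .
\]
Take a good $j$ and $e\perp x_j$. It follows that there is a good $j'$ such that the angle $\vartheta$ between $x_j$ and $x_{j'}$ has $\sin^2\vartheta\ge1/3$.

Fix such a pair $j,j'$ and all the multipliers except $V_j,V_{j'}$. Divide the possible values of $(x_j,x_{j'})$ into at most $CN$ cells, in each of which both vectors vary by a relative amount at most $1/1000$.

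Consider two configurations in the same cell, whose multipliers differ by $(v,v')$, with bases $w^a$ and $\tilde w^a$. By self-adjointness, the $2\times2$ matrix
\[
\la\tilde w^a,(vP_j+v'P_{j'})w^b\ra=\la\tilde L\tilde w^a,w^b\ra-\la\tilde w^a,Lw^b\ra
\]
has norm at most $2\gamma$. It equals $v\,x_j\otimes x_j+v'x_{j'}\otimes x_{j'}$ up to an error of norm at most $\Sigma/100$, where $\Sigma:=|v||x_j|^2+|v'||x_{j'}|^2$.

Testing on unit vectors orthogonal to $x_{j'}$ and to $x_j$ gives $\Sigma/3\le4\gamma+\Sigma/50$. Hence $|v|,|v'|\le CN^d\gamma$. So each cell corresponds to a set of values $(V_j,V_{j'})$ of area at most $CN^{2d}\gamma^2$. Summing over the cells and over the pairs $j,j'$ proves the lemma.

\section{Proof of Lemma \ref{loc}}\label{ab}

We follow the fractional moment method of \cite{AM}. For $B\subset\{D<|j|\le N\}$ let $G_B:=(P_BLP_B)^{-1}P_B$. By \eqref{ell} and Lemma \ref{weg}, $G_B$ exists almost surely and $\mathbb E\|G_B\|^{2/3}<\infty$. Fix a site $k'=(l',j')$ and define
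\[
x(B,j):=e^{|j-j'|/D}\,\mathbb E\|P_jG_B\psi_{k'}\|^{2/3},
\]
\[
W(B,j):=\big(1+\min\{R/2,\mathrm{dist}(j,\mathcal S\cap B)\}\big)^{-4}.
\]
Let $\mathfrak m:=\max_{B,j}x(B,j)/W(B,j)$. We shall use that $W(B,i)\le(1+|i-j|)^4W(B,j)$, that $2m/3>d+4$, and that $e^{|i-j|/D}\le e^q$ whenever $P_jTP_i\ne0$.

Let $w=G_B\psi_{k'}$. If $j\in B\setminus\mathcal S$, the equation for $w$ and (A1) give
\begin{equation}\label{dir}
\|P_jw\|\le\delta_{jj'}+Cc_0\sum_i(1+|i-j|)^{-m}\|P_iw\| .
\end{equation}
Hence $x(B,j)\le1+Cc_0^{2/3}\mathfrak m\,W(B,j)$.

If $j\in B\cap\mathcal S$, then $W(B,j)=1$, and \eqref{dir} still holds with $\|P_j(1-S)w\|$ on the left. For the critical component we use Schur's formula
\[
P_jw=(H+V_j)^{-1}y,\qquad y:=P_j\psi_{k'}-P_jTG_{B\setminus\{j\}}\psi_{k'} .
\]
Here $H$ is self-adjoint on $P_j\HH$, and neither $H$ nor $y$ depends on $V_j$. Boole's inequality (see \cite{AW}) implies that, for every self-adjoint $H$ and all vectors $\psi,y$,
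\[
\int_0^1|\la\psi,(H+v)^{-1}y\ra|^{2/3}dv\le C(\|\psi\|\|y\|)^{2/3}.
\]
By (A2), $W(B\setminus\{j\},j)\le CR^{-4}$. So the critical component contributes at most $C+C\sigma^{2/3}R^{-4}\mathfrak m\le C+Cc_0^{2/3}\mathfrak m$ to $x(B,j)$.

For $c_0$ small we obtain $\mathfrak m\le CR^4+\mathfrak m/2$. Therefore
\begin{equation}\label{fm}
\mathbb E\|P_jG_B\psi_{k'}\|^{2/3}\le C\Theta^4e^{-|j-j'|/D}.
\end{equation}

Now let $D+\ell<|j|\le N-\ell$ and $B=\{i\in\mathbb N^d:|i-j|\le\ell\}$. If $P_BLw=0$, then $P_Bw=-G_BT(1-P_B)w$. The source is supported at distance at least $\ell/2$ from $j$, and its coefficient at $k'$ is at most $\Theta^Cl'^{-2}|w|_X$. Thus $\|P_jw\|\le\Xi_j|w|_X$, where
\[
\Xi_j:=\Theta^C\sum_{j'\in B,\ |j'-j|\ge\ell/2}\ \sum_{l'}l'^{-2}\|P_jG_B\psi_{k'}\| .
\]
By \eqref{fm} and the convergence of $\sum l'^{-4/3}$, we have $\mathbb E\,\Xi_j^{2/3}\le\Theta^CN^de^{-\ell/(2D)}$. This is smaller than any fixed power of $\zeta$ when $\Theta$ is large. So, for any fixed $b$, with probability at least $1-\zeta$ one has $\Xi_j\le\zeta^b$ for all $j$.

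In the situation of the definition of localisation, this bound applies to all indices within $qD$ of $j$. The equation $P_jLw=0$ then bounds $P_jw_{tt}$, and gives $|P_jw|_X\le(\Theta N)^C\zeta^b|w|_X\le\zeta|w|_X$ for $b$ large.

\section{Proof of Lemma \ref{cub}}\label{ac}

We may assume that $\theta$ is smaller than any fixed power of $\beta$, since otherwise the bound is trivial. Let $\mathcal E$ be the event in the statement, and let $B$ be the box of Lemma \ref{cut}(ii).

On $\mathcal E$ the function $\phi:=P_B\varphi$ satisfies $\phi_k=1$, $|\phi|_X\le\beta^{-C}$ and $\|P_BL\phi\|\le\beta^{-C}\theta$. By Lemma \ref{weg}, $\mathcal E$ is therefore contained in an event $\mathcal E_1$ of probability at most $\beta^{-C}\theta$, which depends only on the $V_j$ with $j\in B$. We obtain the second factor $\theta$ from a multiplier outside $B$.

Let $J:=|j(k)|$ be attained by the $i$-th coordinate, and let $P^\sharp$ project on the indices with $j_i\ge3J/2$. Write $\phi=\phi_++\overline{\phi_+}$, where $\phi_+$ contains the positive frequencies in $x_i$. These frequencies lie in $[J-4\ell,J+4\ell]$, and those of $f''(u)$ are at most $\ell$ in modulus. Hence
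\[
g^\sharp:=P^\sharp\big(f''(u)\phi^2\big)=2f''(u)\,\mathrm{Re}\,\phi_+^2,\qquad\|g^\sharp\|^2=2\int f''(u)^2|\phi_+|^4 .
\]
The function $\phi_+$ has $L^2$ norm at least $1/\sqrt2$ and $C^1$ norm at most $\beta^{-C}$. So $|\phi_+|\ge1/C$ on some cube of side $\beta^C$, and (A3) gives $\|g^\sharp\|\ge\beta^C$.

Moreover $g^\sharp\in\HH'$, $Lg^\sharp=P^\sharp Lg^\sharp$ and $\|Lg^\sharp\|\le\beta^{-C}$. By Lemma \ref{cut}(ii),
\[
\|g^\sharp\|^2=\la g^\sharp,g\ra+O(\beta^{-C}\zeta)=\la Lg^\sharp,P^\sharp Gg\ra+O(\beta^{-C}\zeta).
\]
So there are a constant $C_2$ and an index $j'$, with $|j'|\le N$ and $j'_i\ge3J/2$, such that
\begin{equation}\label{low}
\|P_{j'}Gg\|\ge\beta^{C_2}.
\end{equation}
In particular $j'\notin B$ and $|j'|>D$.

Fix $j'$ and all multipliers except $V_{j'}$. Consider two values of $V_{j'}$, differing by $v$, for which both $\mathcal E$ and \eqref{low} hold, and mark the second by a tilde. The resolvent identity gives
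\[
\tilde G-G=-v\tilde GP_{j'}G,\qquad\tilde\varphi-\varphi=-v\tilde GP_{j'}\varphi=O(\beta^{-C}\zeta).
\]
Consequently
\[
\tilde a_3-a_3=3v\,\|P_{j'}Gg\|^2+O\big(\beta^{-C}(v^2+\zeta)\big).
\]
The left side is at most $2\theta$ in modulus. So there is $C_3$ such that $|v|\le\beta^{C_3}$ implies $|v|\le\beta^{-C}\theta$. Covering $[0,\bar v]$ by intervals of length $\beta^{C_3}$, we see that these values of $V_{j'}$ form a set of measure at most $\beta^{-C}\theta$.

This set is empty outside $\mathcal E_1$, and $\mathcal E_1$ does not depend on $V_{j'}$. Fubini's theorem and a sum over $j'$ give $\mathbb P(\mathcal E)\le\beta^{-C}\theta^2$.

\end{document}
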